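\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\ii}{{\rm i}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Id}{Id}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Solvability implies well-posedness and causality]{Hyperbolic systems with variable multiplicities: solvability implies well-posedness and causality}
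\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Cauchy problem for first order hyperbolic systems of any size, in any space dimension, with smooth coefficients depending on time and space. Nothing is assumed on the multiplicities, the Jordan structure or the lower order terms. First, we show that the existence of a solution for every smooth right-hand side already implies uniqueness and well-posedness in all Sobolev spaces, with a fixed loss of derivatives. We characterise this property by a necessary and sufficient microlocal condition. Second, we prove that for every well-posed system singularities travel along generalised bicharacteristics. Well-posed differential systems also have finite propagation speed and can be solved from any spacelike hypersurface. An explicit example shows that, in contrast, well-posedness need not survive the reversal of time.
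\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the Cauchy problem
\begin{equation}\label{CP}
\left\{\begin{aligned}
&Pu:=D_tu-A(t,x,D_x)u-B(t,x,D_x)u=f,\quad (t,x)\in[0,T]\times\R^n,\\
&u|_{t=0}=u_0,
\end{aligned}\right.
\end{equation}
where $D=-\ii\partial$. Here $A$ and $B$ are $m\times m$ matrices with symbols in $C^\infty([0,T],S^1_{1,0})$ and $C^\infty([0,T],S^0_{1,0})$, the symbol estimates being uniform in $x$. For $|\xi|\ge1$ the symbol of $A$ equals a matrix $a(t,x,\xi)$ which is positively homogeneous of degree one in $\xi$. Our only structural assumption is hyperbolicity:
\[
\text{the eigenvalues $\lambda_1\le\dots\le\lambda_m$ of $a(t,x,\xi)$ are real.}
\]
We call $P$ \emph{differential} if $A=\sum A_j(t,x)D_{x_j}$ and $B=B(t,x)$.

When the eigenvalues are multiple, well-posedness depends on Levi conditions on $B$ and usually comes with a loss of derivatives. A result of this kind, which is our starting point, is due to Garetto, J\"ah and Ruzhansky. It needs only continuity in $t$.

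\begin{known}[{\cite{GJR1}}]\label{thmA}
Let $A$ be upper triangular with real diagonal symbols, and let the entries $b_{ij}$ of $B$ have order $j-i$ for $i>j$. If the $k$-th components of $u_0$ and $f$ lie in $H^{\sigma+k-1}$ and $C([0,T],H^{\sigma+k-1})$ for all $k$, then \eqref{CP} has a unique solution with $k$-th component in $C([0,T],H^{\sigma+k-1})$.
\end{known}

The same paper asks which lower order terms give well-posedness, and when a system can be microlocally reduced to triangular form. Its sequels \cite{GJR2,RS} carry out the microlocal analysis of solutions under a finite type condition on the characteristics, following \cite{KR}. One difficulty stands in the way of a general theory. The commutator of $P$ with a cut-off has order zero and in general violates the Levi conditions. An estimate with loss of derivatives therefore cannot be localised, patched together or conjugated by a weight in the usual manner. This raises two questions.

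\begin{itemize}
\item[(Q1)] \emph{What is the obstruction to the well-posedness of \eqref{CP}, and is it microlocal? In particular, is it enough to reduce $P$ to a good form separately near each point of phase space?}
\item[(Q2)] \emph{Does well-posedness by itself force solutions to propagate according to the geometry of the principal symbol? Is it independent of the choice of the time variable?}
\end{itemize}

We first recall what is known. For constant coefficients G\aa rding's theory \cite{Gar} is complete. Well-posedness implies finite propagation speed, and it is invariant under changes of the timelike direction and under time reversal. For variable coefficients, necessary conditions are obtained from localised asymptotic solutions, as in the work of Lax \cite{Lax} and Ivrii and Petkov \cite{IP}. They are known to be sufficient in particular classes, such as analytic $2\times2$ systems in two variables \cite{Ni2}. Further sufficient conditions in the spirit of Theorem \ref{thmA} are given in \cite{GS}.

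For analytic or Gevrey coefficients, uniqueness and propagation in the corresponding category hold whatever the lower order terms are. This follows from the work of Kashiwara and Kawai \cite{KK}, Bronshtein \cite{Br2}, Wakabayashi \cite{W1,W2}, who introduced the generalised bicharacteristics used below, and Kajitani and Wakabayashi \cite{KW1}. For $C^\infty$ coefficients even uniqueness can fail, as Colombini, Jannelli and Spagnolo showed \cite{CJS}, and positive results have relied on additional structure. Singularities were studied for symmetric systems by Ivrii \cite{Iv}, and for operators with transverse propagation cone by Nishitani \cite{Ni1}. M\'etivier \cite{Met} proved invariance under changes of the time variable, local uniqueness and finite speed for systems with a Lipschitz symmetriser; see also \cite{JMR}. Closest to our aims is the work of Kajitani and Wakabayashi \cite{KW2,KW3}. They derive propagation of singularities and well-posedness from microlocal estimates of Carleman type, which are then to be verified for each class of operators. Here we assume no such estimate and no symmetriser.

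\smallskip
We now fix some notation. For an interval $I=[t_-,t_+]\subset[0,T]$ we write $\cH^\sigma(I)=L^2(I,H^\sigma(\R^n))$, with norm $\|\cdot\|_\sigma$. The union and the intersection of these spaces are $\cH^{-\infty}(I)$ and $\cH^\infty(I)$, and
\[
\cU(I)=\{u:\ u,\partial_tu\in\cH^\infty(I),\ u(t_-)=0\}.
\]
We omit $I$ when it is $[0,T]$ or is clear from the context. Fix $\chi\in C_0^\infty(\{|x|<2\})$ with $0\le\chi\le1$ and $\chi=1$ for $|x|\le1$. For $w=(y,\eta)\in\R^{2n}$ and $r,h>0$ put
\[
\chi_{w,r}=\chi\Big(\frac{x-y}r\Big)\,\chi\Big(\frac{hD_x-\eta}r\Big).
\]
An \emph{unstable packet} for $P$ consists of numbers $h_k\to0$, intervals $I_k$ with $|I_k|\to0$, points $w_k=(y_k,\eta_k)$ with $1/2\le|\eta_k|\le2$, and functions $u_k\in\cU(I_k)$ such that, with $h=h_k$,
\[
\|u_k\|_0=1,\qquad \|Pu_k\|_\sigma+\|(1-\chi_{w_k,r})u_k\|_\sigma=O(h_k^M)\quad\text{for all }\sigma,M,r>0.
\]
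Thus it is an asymptotic solution which grows out of zero data while staying concentrated at one point of phase space. Our answer to (Q1) is the following.

\begin{thm}\label{main1}
The following statements are equivalent.
\begin{itemize}
\item[(i)] For $u_0=0$ and every $f\in C^\infty([0,T],H^\infty)$, problem \eqref{CP} has at least one solution in $\cH^{-\infty}$.
\item[(ii)] There are $\sigma_0\in\R$, $N\ge0$ and $C$ such that $\|u\|_{\sigma_0}\le C\|Pu\|_{\sigma_0+N}$ for all $u\in\cU([0,T])$.
\item[(iii)] There is no unstable packet for $P$.
\item[(iv)] There is $N\ge0$ such that, for all $\sigma\in\R$, $f\in\cH^{\sigma+N}$ and $u_0\in H^{\sigma+N+1}$, problem \eqref{CP} has exactly one solution in $\cH^{-\infty}$, and
\[
\|u\|_\sigma\le C_\sigma\big(\|f\|_{\sigma+N}+\|u_0\|_{H^{\sigma+N+1}}\big).
\]
\end{itemize}
The same $N$ can be taken in {\rm(ii)} and {\rm(iv)}.
\end{thm}

We say that $P$ is \emph{well-posed} if these conditions hold. Of Hadamard's three requirements, existence thus implies the other two. Condition (iii) is not an algebraic Levi condition. It says that the method of localised asymptotic solutions detects every ill-posed system. It also shows that microlocal reductions suffice, with no compatibility between them (Corollary \ref{cor:models}).

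\smallskip
To answer (Q2), let $\Xi=\R^n$ if $P$ is differential and $\Xi=\R^n\setminus0$ otherwise, and put
\[
Z=\{z=(t,x,\tau,\xi):0<t<T,\ \xi\in\Xi\},\qquad p(z)=\det(\tau-a(t,x,\xi)).
\]
Let $\Sigma$ be the zero set of $p$ in $Z$. For $z\in\Sigma$ let $p_z$ be the first non-zero homogeneous term of the Taylor series of $p$ at $z$. We write $H_\phi$ for the Hamilton field of $\phi$, so that $H_t=-\partial_\tau$, and $\Gamma_z$ for the component of $H_t$ in $\{p_z\ne0\}$. A smooth real function $\phi$ is a \emph{time function} at $z$ if $H_\phi(z)\in\Gamma_z$. Set
\[
K_z=\{V:\ dt(V)=1,\ d\phi(V)\ge0\text{ for all time functions $\phi$ at }z\}.
\]
A \emph{generalised bicharacteristic} is a locally Lipschitz curve $z(t)$ in $\Sigma$, parametrised by $t$, with $\dot z(t)\in K_{z(t)}$ almost everywhere. At simple characteristics it is an ordinary bicharacteristic.

\begin{thm}\label{main2}
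Let $P$ be well-posed and let $u,f\in\cH^{-\infty}$ satisfy \eqref{CP}. Every point of $Z$ in $\WF(u)\setminus\WF(f)$ is the final point of a generalised bicharacteristic $z(t)$, $t_1<t\le t_0$, contained in $\WF(u)\setminus\WF(f)$, such that either $t_1=0$, or $z(t)$ tends to a point of $\WF(f)$ as $t\to t_1$. If $t_1=0$ and $f\in\cH^\infty$, then $(x(t),\xi(t))$ tends to a point of $\WF(u_0)$ as $t\to0$.
\end{thm}

For differential $P$ let $\Gamma(t,x)$ be the component of $(1,0)$ in $\{(\tau,\xi):p(t,x,\tau,\xi)\ne0\}$. A Lipschitz curve $(t,x(t))$ is \emph{causal} if, for almost every $t$, we have $\tau+\dot x\cdot\xi\ge0$ on $\Gamma(t,x(t))$.

\begin{thm}\label{main3}
Let $P$ be differential and well-posed.
\begin{itemize}
\item[(a)] If $u,f\in\cH^{-\infty}$ satisfy \eqref{CP}, then every point of $\supp u$ with $0<t<T$ is reached, forward in time, by a causal curve starting in $\supp f\cup(\{0\}\times\supp u_0)$.
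\end{itemize}
Let moreover $0<t_0<T$, and let $\varphi(t,x)$ be smooth with $\varphi(t_0,x_0)=0$ and $d\varphi(t_0,x_0)\in\Gamma(t_0,x_0)$.
\begin{itemize}
\item[(b)] A distribution which solves $Pu=0$ near $(t_0,x_0)$ and vanishes for $\varphi<0$ vanishes near $(t_0,x_0)$.
\item[(c)] There is a neighbourhood $\Omega$ of $(t_0,x_0)$ such that for all smooth $f,g$ there is a smooth $u$ with $Pu=f$ in $\Omega\cap\{\varphi\ge0\}$ and $u=g$ on $\Omega\cap\{\varphi=0\}$.
\end{itemize}
\end{thm}

The remaining invariance of G\aa rding's theory does not extend to variable coefficients.

\begin{thm}\label{main4}
Let $V\in C^\infty(\R)$ be non-decreasing, equal to $0$ for $x\le0$ and to $e^{-1/x}$ for $0<x\le1/2$, and constant for $x\ge1$. For every $T>0$ the Cauchy problem on $[0,T]\times\R^2$ for
\[
L=\partial_t\big(\partial_t^2-\partial_x^2-V(x)\partial_y^2\big)-\tfrac14V'(x)\partial_y^2,
\]
written as a $3\times3$ system, is well-posed with data at $t=0$ and is not well-posed with data at $t=T$.
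\end{thm}

Theorems \ref{main1}--\ref{main3} rest on one observation. At frequency $1/h$, well-posedness is a polynomial bound in $1/h$, so it is insensitive to perturbations of size $O(h^\infty)$. Such a perturbation suffices to make $P$ analytic along any one Hamilton flow. The perturbed operator then admits exponential weights, and against these the Levi conditions play no role. We use the weights only to locate a solution, and the polynomial bound only to estimate its size.

Theorem \ref{main1} is proved in Section \ref{sec:wp}, and Theorems \ref{main2} and \ref{main3} in Section \ref{sec:prop}. Section \ref{sec:ex} contains the application to triangular systems and the proof of Theorem \ref{main4}.

\section{Well-posedness in Sobolev spaces}\label{sec:wp}

In this section we construct approximate solutions for an arbitrary hyperbolic system and deduce Theorem \ref{main1}. We write $G=A+B$, so that $P=D_t-G$. An operator $E$ is called \emph{causal} if $Eg=0$ for $t<t'$ whenever $g=0$ for $t<t'$.

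\subsection{Auxiliary remarks}

We shall use Bronshtein's theorem in the following form.

\begin{known}[\cite{Br1,PR}]\label{thmB}
Let a monic polynomial of degree $m$ have only real roots and coefficients which are smooth on an open ball. Its increasingly ordered roots are Lipschitz on any smaller concentric ball, with a constant bounded in terms of $m$, the two balls and the $C^m$ norms of the coefficients.
\end{known}

Hence the $\lambda_j$ are locally Lipschitz on $(0,T)\times\R^n\times\Xi$, and for all $t\in[0,T]$
\begin{equation}\label{lip}
|\nabla_x\lambda_j|\le C_0|\xi|,\qquad|\nabla_\xi\lambda_j|\le C_0 .
\end{equation}

We also need the semiclassical calculus, see \cite[Chapters 7 and 8]{DS} and \cite[Chapter 4]{Zw}, either in $x$ or in $(t,x)$. The parameter $h>0$ is always small. Let $S(1)$ be the class of symbols which are bounded with all derivatives, uniformly in $h$, and let $\Op$ be the semiclassical Weyl quantisation. Unless stated otherwise, $O(\cdot)$ refers to norms in $L^2$. We have
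\[
\|\Op(c)\|\le C\sum_{|\alpha|\le M_n}h^{|\alpha|/2}\sup|\partial^\alpha c|,
\]
and, for scalar $\phi\in S(1)$,
\[
\Op(c_1)\Op(c_2)-\Op(c_1c_2),\quad \tfrac\ii h[\Op(\phi),\Op(c)]-\Op(H_\phi c)\ \in\ h\Op(S(1)).
\]
The norms of these remainders are controlled by a number of seminorms depending only on $n$.

We say that $Q\in\Op(S(1))$ is \emph{supported} in a closed set if its symbol is uniformly $O(h^\infty)$, with all derivatives, outside that set. Let $\phi\in S(1)$ be real, so that $\Phi=\Op(\phi)$ is bounded and self-adjoint. For $g\in C_0^\infty(\R)$ the operator $g(\Phi)$ belongs to $\Op(S(1))$ and is supported in $\phi^{-1}(\supp g)$. Hence, for $\alpha<\beta$, the spectral projections of $\Phi$ satisfy
\begin{equation}\label{spec}
\one_{\Phi>\beta}\,Q,\ \ Q\,\one_{\Phi>\beta}=O(h^\infty)\quad\text{if $Q$ is supported in }\{\phi\le\alpha\},
\end{equation}
and likewise with the inequalities reversed.

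Throughout,
\[
s=h^\varepsilon,
\]
where $\varepsilon>0$ is small and depends only on $m$ and $n$. In particular $h\le s^{2m+5}$. We set $\cD=\{v\in L^2(\R^{1+n}):D_tv\in L^2\}$.

\begin{lem}\label{lem:inv}
Let $c\in S(1)$ be a matrix symbol with $|c^{-1}|\le Cs^{-m}$, and let $R=O(s^{m+1})$. Then $\Op(c)+R$ is invertible, with inverse $O(s^{-m})$. If instead $c-\tau\in S(1)$, with the same bound for $c^{-1}$, then $\|v\|\le Cs^{-m}\|(\Op(c)+R)v\|$ for $v\in\cD$.
\end{lem}

\begin{proof}
In both cases $e=c^{-1}$ satisfies $|\partial^\alpha e|\le C_\alpha s^{-m(1+|\alpha|)}$, so $\Op(e)=O(s^{-m})$. Moreover $\Op(e)(\Op(c)+R)=\Id+O(hs^{-M}+s)$ with $M=M(m,n)$; in the second case we use $\Op(e)hD_t=\Op(e\tau+\frac{\ii h}2\partial_te)$. The error tends to zero if $\varepsilon M<1$. In the first case the same holds for the product in the other order.
\end{proof}

\subsection{Regularisation along a Hamilton flow}

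For a real function $\phi$ and a symbol $c$ put
\[
[c]_\phi=\sum_{k=0}^m\frac{(\ii s)^k}{k!}H_\phi^kc .
\]
This is the Taylor polynomial of degree $m$ of $\theta\mapsto c\circ e^{\theta H_\phi}$, evaluated at $\theta=\ii s$. Taylor polynomials are multiplicative modulo $\theta^{m+1}$. Therefore, where $c$ and its derivatives are bounded,
\begin{equation}\label{det}
\det[c]_\phi=[\det c]_\phi+O(s^{m+1}).
\end{equation}

\begin{lem}\label{lem:reg}
Let $\phi\in S(1)$ be real, $\Phi=\Op(\phi)$, and $X=\Op(c+hc')$ with $c,c'\in S(1)$. There is an operator $X_s$, depending linearly on $X$, such that
\[
X_s=X+O(h^\infty),\qquad e^{-s\Phi/h}X_se^{s\Phi/h}=\Op([c]_\phi)+O(s^{m+1}).
\]
The same holds on $\cD$ if $c-\tau\in S(1)$, the remainders still being bounded in $L^2$ as stated.
\end{lem}

\begin{proof}
For real $\theta$ let $X^\theta=e^{\ii\theta\Phi/h}Xe^{-\ii\theta\Phi/h}$. The derivative $\partial_\theta^kX^\theta$ is unitarily equivalent to its value at $\theta=0$, which is $\Op(H_\phi^kc)+O(h)$. For $k\ge1$ it is therefore bounded uniformly in $\theta$ and $h$.

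Take $\varrho$ with $\widehat\varrho\in C_0^\infty(\R)$ equal to $1$ near $0$. Then $\varrho$ is entire and rapidly decreasing on horizontal strips, and $\int\varrho(\theta-\zeta)\theta^kd\theta=\zeta^k$ for $\zeta\in\mathbb C$. Define $X_s=\int\varrho(\theta)X^{s\theta}d\theta$. The identity
\[
e^{\ii s\zeta\Phi/h}X_se^{-\ii s\zeta\Phi/h}=\int\varrho(\theta-\zeta)X^{s\theta}d\theta
\]
holds for real $\zeta$, hence for all $\zeta$, since both sides are entire. Insert Taylor's formula of order $M$ for $X^{s\theta}$, whose remainder is $O(|s\theta|^{M+1})$. Taking $\zeta=0$ and $M$ arbitrary gives the first claim. Taking $\zeta=\ii$ and $M=m$ gives the second.

If $c-\tau\in S(1)$, the derivatives of order $k\ge1$ are still bounded on $L^2$, and $\Phi$ is bounded on $\cD$. The same argument then applies to operators from $\cD$ to $L^2$.
\end{proof}

\subsection{Approximate solutions}

Let $\kappa\in C_0^\infty(\Xi)$, $0\le\kappa\le1$, and put
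\[
X(t)=hG(t)\kappa(hD_x)\in\Op(\kappa a+hS(1)).
\]
We call a real function $\psi(x,\xi)\in S(1)$ \emph{slow} if, for every $t$, the functions $\kappa\lambda_j$ have Lipschitz constant at most $\epsilon_m$ along the integral curves of $H_\psi$. The constant $\epsilon_m>0$ depends only on $m$ and is fixed in the next proof. No Levi condition is assumed in the following proposition.

\begin{proposition}\label{prop:approx}
Let $\psi$ be slow and $\ell,\delta>0$. For $j=0,1$ let $Q_j=\alpha_j(x)\beta_j(hD_x)$ be scalar, with $\alpha_j\in S(1)$, $\beta_j\in C_0^\infty$ and $\kappa=1$ near $\supp\beta_j$. Assume that
\[
\psi\le0\ \text{ on }\supp(\alpha_0\beta_0),\qquad\alpha_1\beta_1=1\ \text{ on }\{\psi<\ell+4\delta\}.
\]
Then for $|I|\le\ell$ there is a causal bounded operator $E'$ on $\cH^0(I)$ such that $u=Q_1E'g$ belongs to $\cU(I)$ and, for all $\sigma$ and $M$,
\begin{equation}\label{approx}
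\|Pu-Q_0g\|_\sigma\le C_{\sigma,M}h^M(\|u\|_0+\|g\|_0),\qquad\|E'g\|_0\le2\|u\|_0+\|g\|_0 .
\end{equation}
The estimates are uniform in $I$ and for $\psi,\alpha_j,\beta_j$ in bounded subsets of $S(1)$.
\end{proposition}

\begin{proof}
Let $\Psi=\Op(\psi)$, and let $X_s(t)$ be given by Lemma \ref{lem:reg} with $\phi=-\psi$. Then
\[
Y(t):=e^{s\Psi/h}X_s(t)e^{-s\Psi/h}=\Op([\kappa a]_{-\psi})+O(s^{m+1}).
\]
In particular $Y=O(1)$. Applying the lemma to $\partial_tX$, we also get $\partial_tY=O(1)$.

\smallskip\noindent\textbf{Step 1: frozen time.}
We locate the spectrum of $Y(t)$ by an argument of Bronshtein type, compare \cite{Br2,CNR}. Let $\zeta$ be bounded with $|\im\zeta|\ge s/2$, and let $q=\det(\zeta-\kappa a)$. Then $|q|\ge(s/2)^m$, and slowness gives
\[
\Big|\frac{q\circ e^{-\theta H_\psi}}q-1\Big|\le(1+2\epsilon_m)^m-1,\qquad-s\le\theta\le s.
\]
Replacing the numerator by its Taylor polynomial of degree $m$ changes the quotient by $O(s)$. The value of a polynomial of degree $m$ at $\ii s$ is at most $C_m$ times its maximum modulus on $[-s,s]$. Hence $|[q]_{-\psi}/q-1|\le1/2$ if $\epsilon_m$ is small enough.

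By \eqref{det}, Cramer's rule and Lemma \ref{lem:inv}, we obtain $(\zeta-Y(t))^{-1}=O(s^{-m})$ for $|\im\zeta|\ge s/2$. For large $|\zeta|$ this bound is trivial. Cauchy's integral formula now yields
\begin{equation}\label{frozen}
\|e^{\theta(\ii Y(t)-s)}\|\le Cs^{-m}e^{-\theta s/2},\qquad\theta\ge0 .
\end{equation}

\smallskip\noindent\textbf{Step 2: the propagator.}
Let $U(t,t')$ be the propagator of $hD_tv=X_s(t)v$, which is an ordinary differential equation in $L^2$. As in the Combes--Thomas method \cite{CT}, we consider
\[
\widetilde U(t,t')=e^{-s(t-t')/h}e^{s\Psi/h}U(t,t')e^{-s\Psi/h}.
\]
It solves $h\partial_t\widetilde U=(\ii Y(t)-s)\widetilde U$. Let $0\le t-t'\le hs^{-2}$, so that $Y(t)-Y(t')=O(hs^{-2})$. By \eqref{frozen}, Duhamel's formula and Gronwall's lemma,
\[
\widetilde U(t,t')=e^{(t-t')(\ii Y(t')-s)/h}+O(hs^{-2m-4}).
\]
Thus $\|\widetilde U\|\le Cs^{-m}$ in this range, and $\|\widetilde U\|\le1$ when $t-t'=hs^{-2}$. By composition, $\|\widetilde U\|\le Cs^{-m}$ for all $t\ge t'$. It follows that
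\begin{equation}\label{offdiag}
\|\one_{\Psi>\ell+2\delta}\,U(t,t')\,\one_{\Psi\le\delta}\|\le Cs^{-m}e^{-\delta s/h}=O(h^\infty),\qquad0\le t-t'\le\ell .
\end{equation}

\smallskip\noindent\textbf{Step 3: the solution.}
Define $v=E'g$ by
\[
v(t)=\ii\int_{t_-}^tU(t,t')\,\one_{\Psi\le\delta}\,Q_0g(t')\,dt'.
\]
By \eqref{spec} and \eqref{offdiag}, we have $\|Qv\|_0=O(h^\infty)(\|v\|_0+\|g\|_0)$ whenever $Q$ is supported in $\{\psi\ge\ell+4\delta\}$. This applies to $Q=[X,Q_1]$ and to $Q=1-Q_1$, and the latter choice gives the second inequality in \eqref{approx}. Since $hGQ_1=XQ_1+O(h^\infty)$,
\[
hPQ_1v=hQ_1\one_{\Psi\le\delta}Q_0g+Q_1(X_s-X)v-[X,Q_1]v+O(h^\infty)\|v\|_0 .
\]
Also $Q_1\one_{\Psi\le\delta}Q_0=Q_0+O(h^\infty)$. This proves the first inequality for $\sigma=0$. Because of the frequency cut-offs, $\|Pu-Q_0g\|_\sigma\le C_\sigma h^{-\sigma-1}(\|v\|_0+\|g\|_0)$ for all $\sigma\ge0$. The general case follows by interpolation.
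\end{proof}

We call $w=(y,\eta)$ \emph{admissible} if $1/2\le|\eta|\le2$, or if $\eta=0$ and $P$ is differential.

\begin{cor}\label{cor:local}
For $0<r\le1/100$ there is $\ell(r)\in(0,r]$ with the following property. For admissible $w$ and $|I|\le\ell(r)$, the estimates \eqref{approx} hold with $Q_0=\chi_{w,r}$ and $Q_1=\chi_{w,4r}$, uniformly in $w$ and $I$.
\end{cor}

\begin{proof}
Take $\kappa=1$ near $\{1/4\le|\xi|\le3\}$, or near $\{|\xi|\le3\}$ if $P$ is differential. Take $\delta=\ell$ and
\[
\psi=5\ell\Big(1-\chi\Big(\frac{x-y}{2r}\Big)\chi\Big(\frac{\xi-\eta}{2r}\Big)\Big).
\]
By \eqref{lip} this function is slow when $\ell=\ell(r)$ is small.
\end{proof}

We denote the resulting operator $\chi_{w,4r}E'$ by $E_{w,r}$. It depends also on $h$ and $I$.

\subsection{Existence, uniqueness and loss of derivatives}

Here we prove that (i), (ii) and (iv) in Theorem \ref{main1} are equivalent. Let $Jf=\ii\int_{t_-}^tf\,dt'$, so that $PJ=\Id-GJ$.

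\begin{lem}\label{lem:volterra}
Let $\sigma\le\sigma'$, and let $E:\cH^{\sigma'}(I)\to\cH^\sigma(I)$ be bounded and causal. Assume that $R=\Id-PE$ is bounded from $\cH^{\sigma'}$ to $\cH^{\sigma'+1}$ and that $Ef$ always vanishes at $t_-$. Then there is an operator with the same properties for which $R=0$.
\end{lem}

\begin{proof}
We have $P(E+JR)=\Id-GJR$. Since $R$ is causal,
\[
\|GJRf(t)\|_{H^{\sigma'}}^2\le C\int_{t_-}^t\|f(t')\|^2_{H^{\sigma'}}dt'.
\]
Hence $\|(GJR)^k\|^2\le(CT)^k/k!$ on $\cH^{\sigma'}$, and $(E+JR)\sum_k(GJR)^k$ is the required operator.
\end{proof}

\begin{proposition}\label{prop:exist}
If {\rm(ii)} holds, then for every $\sigma$ there is a bounded causal right inverse $\cH^{\sigma+N}\to\cH^\sigma$ of $P$ whose values vanish at $t=0$. In particular {\rm(i)} holds.
\end{proposition}

\begin{proof}
Take a dyadic partition $1=\beta_*(\xi)+\sum_{j\ge j_0}\beta(2^{-j}\xi)$, with $j_0$ large, $\beta_*\in C_0^\infty$ and $\supp\beta\subset\{1/2\le|\xi|\le2\}$. Let $\psi=\psi_0(\log|\xi|)$, where $\psi_0$ is smooth, vanishes on $[-1,1]$, equals $T+4$ outside a compact set, and satisfies $C_0|\psi_0'|\le\epsilon_m$. The flow of $H_\psi$ moves only $x$, with speed $|\psi_0'|/|\xi|$. By \eqref{lip}, $\psi$ is slow for every $\kappa$.

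Choose $\beta_1\in C_0^\infty(\R^n\setminus0)$ equal to $1$ on $\{\psi<T+4\}$. Apply Proposition \ref{prop:approx} with $h=2^{-j}$, $\ell=T$, $\delta=1$, $Q_0=\beta(hD_x)$, $Q_1=\beta_1(hD_x)$ and $g=g_j:=Q_1f$. The resulting function $u_j$ has frequencies $|\xi|\asymp1/h$. Thus (ii) and \eqref{approx} give
\[
h^{-\sigma_0}\|u_j\|_0\le Ch^{-\sigma_0-N}\|g_j\|_0+O(h^\infty)(\|u_j\|_0+\|g_j\|_0).
\]
For $j\ge j_0$ we conclude that $\|u_j\|_0\le C2^{jN}\|g_j\|_0$. Then \eqref{approx} shows that $Pu_j-\beta(hD_x)f$ is $O(h^\infty)\|g_j\|_0$ in every $\cH^\sigma$.

By almost orthogonality, $Ef=\sum u_j$ defines a bounded causal operator from $\cH^{\sigma+N}$ to $\cH^\sigma$, and $\Id-PE$ is smoothing in $x$. The series for $\partial_tEf$ converges in $\cH^{\sigma-1}$, so $Ef$ vanishes at $t=0$. Lemma \ref{lem:volterra} applies.
\end{proof}

After the substitution $t\mapsto T-t$, the operator $-P^*$ is again of the form \eqref{CP} and hyperbolic. Denote by (i$^*$) and (ii$^*$) the corresponding conditions for $P^*$, with data at $t=T$.

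\begin{lem}\label{lem:baire}
Condition {\rm(i)} implies {\rm(ii$^*$)}.
\end{lem}

\begin{proof}
We use H\"ormander's argument \cite[Lemma 26.4.5]{Hor}. Let $v,\partial_tv\in\cH^\infty$ with $v(T)=0$. If $Pu=f$ and $u(0)=0$, then $(f,v)=(u,P^*v)$. Hence $(f,v)$ is separately continuous when $f$ varies in the Fr\'echet space $C^\infty([0,T],H^\infty)$ and $v$ in the metrisable space with seminorms $\|P^*v\|_k$. By the Banach--Steinhaus theorem there is $k$ such that
\[
|(f,v)|\le C\|f\|_{C^k([0,T],H^k)}\|P^*v\|_k .
\]
To remove the time derivatives, write $f=Pu'+f'$ with $u'=\sum_{j=0}^kJ(GJ)^jf$ and $f'=(GJ)^{k+1}f$. Then $\|u'\|_0+\|f'\|_{C^k([0,T],H^k)}\le C\|f\|_{2k+1}$ and $(f,v)=(u',P^*v)+(f',v)$. Therefore $\|v\|_{-2k-1}\le C\|P^*v\|_k$.
\end{proof}

Applying Proposition \ref{prop:exist} and Lemma \ref{lem:baire} to both $P$ and $P^*$, we obtain
\[
\text{(i)}\Rightarrow\text{(ii$^*$)}\Rightarrow\text{(i$^*$)}\Rightarrow\text{(ii)}\Rightarrow\text{(i)}.
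\]
Assume these conditions, and let $E$ be the right inverse of Proposition \ref{prop:exist}. Then $u=u_0+E(f+Gu_0)$ solves \eqref{CP} and obeys the estimate in (iv). For uniqueness, let $u\in\cH^\sigma$ satisfy $Pu=0$ and $u(0)=0$. Given $g\in\cH^\infty$, solve $P^*v=g$, $v(T)=0$, with $v\in\cH^{1-\sigma}$. Then $(u,g)=(Pu,v)=0$, so $u=0$. Thus (iv) holds. Conversely, (iv) implies (ii) with the same $N$.

We record one more consequence of these conditions. Let $u\in\cU(I)$ and extend it by zero. Proposition \ref{prop:exist} for $P^*$ gives $v$ with $P^*v=u$, $v=0$ for $t\ge t_+$, and $\|v\|_{-N'}\le C\|u\|_0$. Since $\|u\|_0^2=(Pu,v)_{L^2(I\times\R^n)}$, we get
\begin{equation}\label{apriori}
\|u\|_0\le C\|Pu\|_{N'}\qquad\text{for all }I\subset[0,T],\ u\in\cU(I).
\end{equation}

\subsection{The microlocal criterion}

Estimate \eqref{apriori} excludes unstable packets. To complete the proof of Theorem \ref{main1}, it remains to show that (iii) implies (i).

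\smallskip\noindent\textbf{Step 1: a polynomial bound.}
We claim that there are $r$, $N$ and $h_0$ such that
\begin{equation}\label{poly}
\|E_{w,r}\,g\|_0\le h^{-N}\|g\|_0
\end{equation}
for all $h\le h_0$, $|I|\le\ell(r)$, and $w=(y,\eta)$ with $1/2\le|\eta|\le2$.

Suppose not, and let $r=1/k$ with $k\ge100$. For arbitrarily small $h$ there are $w$, $I$ and $g$ such that $u=E_{w,r}\,g$ satisfies $\|u\|_0=1$, while $\|g\|_0\le h^{3k}$. By \eqref{approx} we can choose such data, with $h=h_k\le e^{-k}$, so that
\[
\|Pu_k\|_k+\|(1-\chi_{w_k,9/k})u_k\|_k\le h_k^k .
\]
For fixed $r'$, $\sigma$ and $M$, the operator $(1-\chi_{w_k,r'})\chi_{w_k,9/k}$ is $O(k^Ch_k^M)$ from $L^2$ to $H^\sigma$, with $C=C(\sigma,M)$. Hence $(u_k)$ is an unstable packet, contrary to (iii).

\smallskip\noindent\textbf{Step 2: summation.}
Fix $I$ with $|I|\le\ell(r)$, and take $\beta$ as in the proof of Proposition \ref{prop:exist}. Write $\beta$ as a finite sum of smooth functions $\beta^l$ supported in balls $|\xi-\eta_l|<r/2$, with $1/2\le|\eta_l|\le2$. Let $1=\sum\alpha^\nu(x)$ be a partition of unity by lattice translates, with $\alpha^\nu$ supported in $|x-y_\nu|<r/2$. For $w=(y_\nu,\eta_l)$ put $g_w=\alpha^\nu\beta^l(hD_x)f$ and $u_w=E_{w,r}\,g_w$. Then
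\[
\sum_w\|g_w\|_0^2\le Ch^{2N+2}\|f\|_{N+1}^2,\qquad\sum_w\chi_{w,r}g_w=\beta(hD_x)f+O(h^\infty)\|f\|_0 .
\]
The second relation holds in every $\cH^\sigma$ by the calculus, the sum of the symbols being locally finite.

Cutting off the kernel of $G$, write $P=P'+R_0$, where $R_0$ has order $-\infty$ in $x$ and $P'$ enlarges supports in $x$ by at most $1$. Since $\eta_l$ stays away from $0$, the operator $R_0\chi_{w,4r}$ is $O(h^\infty)$ from $L^2$ to every $H^k$. By \eqref{approx} and \eqref{poly}, $P'u_w-\chi_{w,r}g_w$ is therefore $O(h^\infty)\|g_w\|_0$ in every $\cH^k$. This function and $u_w$ are supported in $|x-y_\nu|\le2$, and these balls have bounded overlap. Hence $u^{(h)}=\sum_wu_w$ satisfies
\[
\|u^{(h)}\|_0\le Ch\|f\|_{N+1},\qquad\|P'u^{(h)}-\beta(hD_x)f\|_k=O(h^\infty)\|f\|_{N+1}.
\]
Thus $Ef=\sum_{j\ge j_0}u^{(2^{-j})}$ is causal and bounded from $\cH^{N+1}(I)$ to $\cH^0(I)$, and it vanishes at $t_-$ as before. Both $\Id-P'E$ and $R_0E$ are smoothing in $x$. Lemma \ref{lem:volterra} gives (i), and hence (iv), on $I$.

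On such an interval, solutions with data in $H^\infty$ and $\cH^\infty$ are continuous with values in $H^\infty$. Solving successively on finitely many intervals gives (i) on $[0,T]$. This proves Theorem \ref{main1}. \qed

\section{Propagation of singularities and supports}\label{sec:prop}

In this section $P$ is well-posed. We treat singularities and supports together by means of the set
\[
W(u)=Z\cap\big(\WF(u)\cup(\supp u\times\{0\})\big).
\]
This is the part in $Z$ of the semiclassical wave front set of the $h$-independent distribution $u$, see \cite[Section 8.4]{Zw}. That is, $z\notin W(u)$ if and only if $\Op(c)u=O(h^\infty)$ for some $c\in C_0^\infty(Z)$ with $c(z)\ne0$, where $u$ is extended by zero outside $[0,T]$. By elliptic regularity, $W(u)\subset\Sigma\cup W(Pu)$.

By \eqref{approx} and \eqref{apriori}, the operators $E_{w,r}=\chi_{w,4r}E'$ of Corollary \ref{cor:local} now satisfy
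\begin{equation}\label{tame}
\|E'g\|_0\le Ch^{-N'}\|g\|_0,\qquad\|(PE_{w,r}-\chi_{w,r})g\|_\sigma=O(h^\infty)\|g\|_0
\end{equation}
for all admissible $w$, including those with $\eta=0$.

\subsection{Time functions}

The facts in this subsection are due in substance to Bronshtein and Wakabayashi \cite{W3}. For analytic symbols see \cite[Section 8.7]{Hor}. We include proofs, since we need a variant with absorption.

Let $z\in\Sigma$, and let $\mu$ be the multiplicity of $\tau$ as an eigenvalue. Since the $\lambda_j$ are Lipschitz, $p(z+Y)=O(|Y|^\mu)$. Since they are real, $|p(z+Y+\zeta H_t)|\ge c|\im\zeta|^\mu$ for small real $Y$ and small complex $\zeta$. Thus $p_z$ has degree $\mu$ and is hyperbolic with respect to $H_t$. By G\aa rding's theorem \cite[Lemma 8.7.3]{Hor}, $\Gamma_z$ is an open convex cone, and
\begin{equation}\label{garding}
p_z(Y'+\ii Y)\ne0\qquad\text{for real $Y'$ and }Y\in\Gamma_z .
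\end{equation}
By convex duality, $K_z$ is non-empty, compact and convex, and
\begin{equation}\label{dual}
\text{$\phi$ is a time function at $z$}\iff d\phi(V)>0\text{ for all }V\in K_z .
\end{equation}
By \eqref{lip}, $p_z$ has no zeros in the convex set $-Y_\tau>C'|Y_t|+C_0|\xi||Y_x|+C_0|Y_\xi|$, where $C'$ is locally bounded on $Z$. This set lies in $\Gamma_z$, so every $V\in K_z$ satisfies
\begin{equation}\label{speed}
|V_x|\le C_0,\qquad|V_\xi|\le C_0|\xi|,\qquad|V_\tau|\le C'.
\end{equation}

\begin{lem}\label{lem:cones}
\begin{itemize}
\item[(a)] The set $\{(z,Y):z\in\Sigma,\ Y\in\Gamma_z\}$ is open in $\Sigma\times\R^{2n+2}$. Consequently $z\mapsto K_z$ has closed graph.
\item[(b)] Let $\phi$ be a time function at $z_0\in\Sigma$. Let $b\ge0$ be a smooth function with $b(z_0)=0$, and let $q=\det(\tau-a-\ii b)$. Then $|[q]_\phi|\ge cs^m$ in a fixed neighbourhood of $z_0$, for small $s>0$.
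\end{itemize}
\end{lem}

\begin{proof}
Let $Y\in\Gamma_{z_0}$ and $\mu=\deg p_{z_0}$. Consider a smooth function $F(\theta,\omega,\gamma)$ of real variables near $(0,\omega_0,0)$ which has no zeros for $\gamma>0$ and satisfies
\[
F(\theta,\omega_0,\gamma)=p_{z_0}(\theta Y+\ii\gamma H_t)+O\big((|\theta|+|\gamma|)^{\mu+1}\big).
\]
By the Malgrange preparation theorem \cite[Theorem 7.5.5]{Hor}, $F=eQ$ near $(0,\omega_0,0)$. Here $e$ is smooth and non-zero, and $Q$ is a monic polynomial of degree $\mu$ in $\theta$ whose other coefficients are smooth in $(\omega,\gamma)$ and vanish at $(\omega_0,0)$. For $\gamma>0$ it has no real roots, so the number of its roots in the lower half-plane is constant. As $\gamma\to0$,
\[
\gamma^{-\mu}Q(\gamma\theta,\omega_0,\gamma)\to p_{z_0}(\theta Y+\ii H_t)/p_{z_0}(Y).
\]
By \eqref{garding}, all roots of the limit have $\im\theta<0$. Hence the same is true of $Q$ for $\gamma>0$, and the roots of $Q(\cdot,\omega,0)$ lie in $\im\theta\le0$. If $F$ has no zeros for $\gamma<0$ either, the same argument places them also in $\im\theta\ge0$, so they are real.

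(a) Take $F=p(z+\theta Y'+\ii\gamma H_t)$, with $\omega=(z,Y')$ near $(z_0,Y)$. Then $Q(\cdot,\omega,0)$ has real roots. Suppose that $\theta=0$ is a root of multiplicity $\nu$. Theorem \ref{thmB} gives $p(z+Y'')=O(|Y''|^\nu)$, while $p(z+\theta Y')$ vanishes exactly to order $\nu$. Therefore $p_z(Y')\ne0$. Now apply this at every point of the compact segment $[H_t,Y]\subset\Gamma_{z_0}$. It follows that $p_z\ne0$ on $[H_t,Y']$ for $(z,Y')$ near $(z_0,Y)$, and so $Y'\in\Gamma_z$.

(b) Take $\omega=z$, $z_\theta=e^{\theta H_\phi}z$ and $F=p\big(z_\theta+\ii(b(z_\theta)+\gamma)H_t\big)$. The assumptions hold with $Y=H_\phi(z_0)$, because $db(z_0)=0$. We obtain
\[
[q]_\phi(z)=\big(e(0,z,0)+O(s)\big)Q(\ii s,z,0)+O(s^{m+1}),
\]
and $|Q(\ii s,z,0)|\ge s^\mu\ge s^m$.
\end{proof}

\subsection{First step: microlocal uniqueness}

The next statement is the $C^\infty$ counterpart of the microlocal Holmgren theorems of \cite{KK,KW1}.

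\begin{proposition}\label{prop:holmgren}
Let $u,f\in\cH^{-\infty}$ and $Pu=f$. Let $z_0\in\Sigma\setminus W(f)$, and let $\phi_0$ be a time function at $z_0$. If $\phi_0\ge\phi_0(z_0)$ on $W(u)$ near $z_0$, then $z_0\notin W(u)$.
\end{proposition}

\begin{proof}
By homogeneity we may assume that $z_0=(t_0,x_0,\tau_0,\xi_0)$ with $|\xi_0|\in\{0,1\}$. Subtracting a constant from $\phi_0$ and adding $|z-z_0|^2$, we may also assume that
\begin{equation}\label{convex}
\phi_0(z_0)=0,\qquad\phi_0(z)\ge|z-z_0|^2\quad\text{on $W(u)$ near }z_0 .
\end{equation}
Let $w=(x_0,\xi_0)$ and $0<r\le1/100$. Let $I=[t_0-3d,t_0+3d]\subset(0,T)$ with $6d\le\ell(r)$, and take $\kappa$ as in the proof of Corollary \ref{cor:local}. Choose a smooth $b_1(x,\xi)\ge0$ which vanishes where $\max(|x-x_0|,|\xi-\xi_0|)\le20r$ and equals $1$ where this maximum is at least $24r$. The set $\Sigma_0=\{z\in\Sigma:t\in I,\ b_1=0\}$ is compact.

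\smallskip\noindent\textbf{Step 1: a global time function.}
Let $B_\rho$ be the closed ball of radius $\rho$ about $z_0$. Using Lemma \ref{lem:cones}(a), fix $\rho<d/3$ such that $\phi_0$ is defined on $B_{2\rho}$ and is a time function on $\Sigma\cap B_\rho$. Likewise fix $0<c_1<1$ such that $\phi_1=t-t_0+c_1|z-z_0|^2$ is a time function on $\Sigma_0$. Put
\[
\delta=c_1\rho^2/2,\qquad\Sigma_1=\Sigma_0\cap\{|t-t_0|\le\delta\}.
\]
Then $\phi_1\ge\delta$ on $\Sigma_1\setminus B_\rho$. Let $g$ be smooth and non-decreasing, zero on $(-\infty,\delta/2]$, constant near $+\infty$, and such that $g'>0$ on $[\delta,\max_{\Sigma_0}\phi_1]$. Let $\omega\in C_0^\infty$ be real, supported in $B_{2\rho}$ and equal to $1$ near $B_\rho$. Define
\[
\phi=1+\omega\,(\phi_0-1)+C_1\,g(\phi_1)\in S(1).
\]
On $\Sigma_1\cap B_\rho$ this is a time function, because $\Gamma_z$ is a convex cone. On $\Sigma_1\setminus B_\rho$ it is a time function if $C_1$ is large, by compactness and Lemma \ref{lem:cones}(a). Moreover $\phi=\phi_0$ near $z_0$, and $\phi\ge1$ outside $B_{2\rho}$. Let $\Phi=\Op(\phi)$.

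\smallskip\noindent\textbf{Step 2: a weighted estimate.}
Let $b_0(t)\ge0$ be smooth, vanish exactly for $|t-t_0|\le\delta$, and equal $1$ for $|t-t_0|\ge d$. Let $\omega_2\in C_0^\infty(0,T)$ be real and equal to $1$ near $I$. On $\R^{1+n}$ consider
\[
\cP=hD_t-\omega_2(t)X(t)-\ii b_0(t)-\ii\Op(b_1).
\]
Its principal symbol is $c=\tau-\omega_2\kappa a-\ii(b_0+b_1)$. Outside any neighbourhood of $\Sigma_1$ the inverse of $c$ is bounded, and hence so is that of $[c]_\phi=c+O(s)$. Near $\Sigma_1$ we have $\omega_2\kappa=1$, and Lemma \ref{lem:cones}(b) with \eqref{det} gives $[c]_\phi^{-1}=O(s^{-m})$. By Lemmas \ref{lem:inv} and \ref{lem:reg} there is $\cP_s=\cP+O(h^\infty)$ such that
\begin{equation}\label{carleman}
\|e^{-s\Phi/h}v\|\le Cs^{-m}\|e^{-s\Phi/h}\cP_sv\|,\qquad v\in\cD .
\end{equation}

\smallskip\noindent\textbf{Step 3: solving exactly in the past.}
Estimate \eqref{carleman} does not tolerate errors of size $O(h^\infty)$ where the weight is large. We use well-posedness to remove them.

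Let $\varpi(t)=\exp(-h^{-1}\int_{t_0}^tb_0)$, so that $(hD_t-\ii b_0)\varpi=\varpi\,hD_t$ as operators. If $S$ is a causal operator on $\cH^0(I)$, then
\begin{equation}\label{weight}
\|\varpi S\varpi^{-1}\|\le\|S\|.
\end{equation}
Indeed, $\|\one_{t\le t'}Sv\|_0^2\le\|S\|^2\|\one_{t\le t'}v\|_0^2$, and the non-increasing function $\varpi^2$ is an integral of the functions $\one_{t\le t'}$ against a positive measure.

Let $\omega_0(t)$ be a cut-off supported in $|t-t_0|<d$ and equal to $1$ for $|t-t_0|\le3\rho$. Let $\omega_1(t)$ be a cut-off supported in the interior of $I$ and equal to $1$ for $|t-t_0|\le2d$. Define
\[
R=h^{-1}\omega_1\,\varpi E_{w,r}\varpi^{-1}\,\omega_0:L^2(\R^{1+n})\to\cD .
\]
By \eqref{tame} and \eqref{weight}, $R=O(h^{-N'-1})$. The operators $PE_{w,r}-\chi_{w,r}$, $(hG-X)E_{w,r}$ and $\Op(b_1)E_{w,r}$ are causal and $O(h^\infty)$, so \eqref{weight} applies to them too. The term in $\cP R$ containing $\omega_1'$ vanishes for $t<t_0$ by causality. For $t>t_0$ it is exponentially small, since $\varpi(t_0+2d)/\varpi(t_0+d)=e^{-d/h}$. Therefore
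\[
\cP_sR=\omega_0\chi_{w,r}+O(h^\infty).
\]
Let $0<c_0<1$ and $\Pi=\one_{\Phi\le c_0}$. The operator $1-\omega_0\chi_{w,r}$ is supported in $\{\phi\ge1\}$, so \eqref{spec} gives $\cP_sR\Pi=\Pi+O(h^\infty)$. Inverting $\Pi\cP_sR$ on the range of $\Pi$ by a Neumann series, we obtain an operator $R'$ with
\begin{equation}\label{exact}
\Pi\cP_sR'\Pi=\Pi,\qquad R'=O(h^{-N'-1}),\qquad\cP_sR'=O(1).
\end{equation}

\smallskip\noindent\textbf{Step 4: conclusion.}
Choose $\rho'<\rho$ so small that, near $B_{2\rho'}$, we have $\phi=\phi_0$ and $b_0=b_1=0$, inequality \eqref{convex} holds, and there is no point of $W(f)$. Let $Q$ be the quantisation of a scalar cut-off supported in $B_{2\rho'}$ and equal to $1$ on $B_{\rho'}$, and put $v=Qu\in\cD$. By pseudolocality,
\[
\cP v=hQf+[\cP,Q]u+O(h^\infty)=[\cP,Q]u+O(h^\infty).
\]
The norms of $v$ and $\cP_sv$ grow at most polynomially in $1/h$. By \eqref{convex}, the support of $[\cP,Q]$ meets $W(u)$ only where $\phi\ge\rho'^2$. With $c_0=\rho'^2/2$, it follows from \eqref{spec} that $\Pi\cP_sv=O(h^\infty)$.

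Set $v'=v-R'\Pi\cP_sv$. By \eqref{exact}, $v'=v+O(h^\infty)$ and $\Pi\cP_sv'=0$. Now \eqref{carleman} yields
\[
\|\one_{\Phi\le c_0/2}\,v'\|\le Cs^{-m}e^{-c_0s/2h}\|\cP_sv'\|=O(h^\infty).
\]
Since $\phi(z_0)=0$, this and \eqref{spec} show that $z_0\notin W(u)$.
\end{proof}

\subsection{Construction of the bicharacteristics}\label{sec:curves}

We now prove Theorem \ref{main2}, with $W$ in place of $\WF$. Let $z_0$ belong to $F=W(u)\setminus W(f)$, which is a locally closed subset of $\Sigma$. We use the proximal aiming scheme of \cite[Chapter 4]{CLSW}.

Let $z$ be close to $z_0$, and let $\bar z$ be a nearest point of $F$. The function $|\cdot-z|^2$ attains its minimum over $F$ at $\bar z$. By Proposition \ref{prop:holmgren} it is not a time function at $\bar z$. So, by \eqref{dual}, there is $V(z)\in K_{\bar z}$ with $(z-\bar z)\cdot V(z)\ge0$. By \eqref{speed},
\[
\operatorname{dist}(z-\epsilon V(z),F)^2\le\operatorname{dist}(z,F)^2+C\epsilon^2,\qquad\epsilon>0.
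\]
The polygons with vertices $z_{k+1}=z_k-\epsilon V(z_k)$ are thus uniformly Lipschitz, and for a fixed short time they stay within $O(\sqrt\epsilon)$ of $F$. A subsequence converges to a curve in $F$ ending at $z_0$. Since $K_z$ is convex and locally bounded and has closed graph, this curve is a generalised bicharacteristic.

Extend it maximally, to an interval $(t_1,t_0]$. By \eqref{speed}, $(x(t),\xi(t))$ has a limit $w=(x_1,\xi_1)$ as $t\to t_1$, and $\xi_1=0$ only if $\xi(t)\equiv0$. If $t_1>0$, then $z(t)$ converges to a point of $W(u)$, and by maximality this point belongs to $W(f)$.

It remains to consider $t_1=0$. We claim that neither of the following can occur:
\begin{itemize}
\item[(1)] $\xi_1\ne0$, $f\in\cH^\infty$ and $w\notin\WF(u_0)$;
\item[(2)] $\xi_1=0$, $(0,x_1)\notin\supp f$ and $x_1\notin\supp u_0$.
\end{itemize}
We may assume that $|\xi_1|\in\{0,1\}$. Put $\tilde u=u-u_0$ and $\tilde f=P\tilde u=f+Gu_0$. In both cases $\chi_{w,4r}^*\tilde f$ and $\chi^*_{w,r}u_0$ are $O(h^\infty)$ in $\cH^0(I)$, for small $r$ and $I=[0,\ell]$ with small $\ell$. The backward problem for $P^*$ is well-posed, so we may apply \eqref{tame} to it. For $g\in\cH^0(I)$ this gives $v=\chi_{w,4r}v'$ with $v(\ell)=0$, $\|v'\|_0\le h^{-C}\|g\|_0$ and $P^*v=\chi_{w,r}g+O(h^\infty)\|g\|_0$ in every $\cH^\sigma$. Hence
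\[
(\tilde u,\chi_{w,r}g)=(\chi_{w,4r}^*\tilde f,v')+O(h^\infty)\|g\|_0=O(h^\infty)\|g\|_0 .
\]
Thus $\chi_{w,r}^*u=O(h^\infty)$ in $\cH^0(I)$. So $W(u)$ has no points with $t<\ell$ and $(x,\xi)$ near $w$, a contradiction. The exclusion of (1) completes the proof of Theorem \ref{main2}. \qed

\subsection{Differential systems}

We now prove Theorem \ref{main3}. At $z=(t,x,0,0)$ the localisation $p_z$ is the polynomial $p(t,x,\cdot,\cdot)$. Hence $\phi$ is a time function at $z$ exactly when $\nabla_{t,x}\phi\in\Gamma(t,x)$, and the generalised bicharacteristics in the zero section are the causal curves. Part (a) is therefore contained in Section \ref{sec:curves}, where (2) was excluded.

In (b), the equation shows that $u$ is locally a smooth function of $t$ with values in distributions. After multiplication by a cut-off we have $u,Pu\in\cH^{-\infty}$, and Proposition \ref{prop:holmgren} applies at $(t_0,x_0,0,0)$ with $\phi_0=\varphi$.

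In (c), the surface $\varphi=0$ is non-characteristic. By Borel's lemma we may assume that $g=0$ and that $f$ is flat on this surface near $(t_0,x_0)$. Let $\Omega\Subset\Omega'$ be small balls about this point, and let $\omega\in C_0^\infty(\Omega')$ equal $1$ on $\Omega$. Solve \eqref{CP} with $u_0=0$ and the smooth right-hand side $\one_{\varphi\ge0}\,\omega f$. The solution is smooth. By \eqref{speed} and Lemma \ref{lem:cones}(a), a causal curve joining two points of $\Omega'$ stays in the region where $d\varphi\in\Gamma(t,x)$, so $\varphi$ does not decrease along it. By (a), $u=0$ in $\Omega\cap\{\varphi\le0\}$. \qed

\begin{remark}
In Proposition \ref{prop:holmgren}, well-posedness enters only through \eqref{apriori}, for functions supported in an arbitrarily small neighbourhood of $(t_0,x_0)$. The local statements therefore hold under this local estimate alone. Note also that a scalar hyperbolic operator of order $m$ reduces in the standard way to a system \eqref{CP} for which $p$ is its principal symbol. Theorems \ref{main1} and \ref{main2} thus cover higher order equations.
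\end{remark}

\section{Applications and examples}\label{sec:ex}

\subsection{Microlocal reduction to triangular form}

The triangularisation theorem of \cite{GJR1} uses eigenvectors which are defined globally and satisfy global non-vanishing conditions. For well-posedness, transformations defined near single points are enough, and they need not have order zero.

\begin{cor}\label{cor:models}
Let the symbols of $A$ and $B$ be periodic in $x$, or independent of $x$ for large $|x|$. Suppose that for every $(t_0,x_0,\xi_0)$ with $\xi_0\ne0$ there are a well-posed system $\widetilde P$ and matrices $S,S'$ of pseudo-differential operators in $x$, of some order $M\ge0$ and smooth in $t$, such that
\[
S'S-\Id\qquad\text{and}\qquad SP-\widetilde PS
\]
have order $-\infty$ in a conic neighbourhood of $(t_0,x_0,\xi_0)$. Then $P$ is well-posed.
\end{cor}

\begin{proof}
Suppose that $(u_k)$ is an unstable packet. After translations in $x$ and passage to a subsequence, $I_k\to\{t_0\}$ and $w_k\to(x_0,\xi_0)$. Then $\widetilde PSu_k=O(h_k^\infty)$ in every $\cH^\sigma$. By \eqref{apriori} for $\widetilde P$, we get $\|Su_k\|_0=O(h_k^\infty)$, and hence $\|u_k\|_{-M}=O(h_k^\infty)$. This contradicts $\|\chi_{w_k,r}u_k\|_0\to1$.
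\end{proof}

For instance, $\widetilde P$ may be a system as in Theorem \ref{thmA} near some points and a symmetric system near others.

If the eigenvalues can be labelled smoothly, as in the triangular case, then $p_z$ is a product of linear forms. The set $K_z$ is then the convex hull of the fields $H_{\tau-\lambda_j}(z)$ with $\lambda_j=\tau$. Theorem \ref{main2} applies with no condition on how the characteristics intersect, and for every $B$ for which the problem is solvable.

\subsection{An irreversible Cauchy problem}

We now prove Theorem \ref{main4}. Let $\Lambda=(1-\Delta)^{1/2}$. The system in question is the one for $U=(\Lambda^2u,\Lambda\partial_tu,\partial_t^2u)$:
\begin{gather*}
\partial_tU_1=\Lambda U_2,\qquad\partial_tU_2=\Lambda U_3,\\
\partial_tU_3=(\partial_x^2+V\partial_y^2)\Lambda^{-1}U_2+\tfrac14V'\partial_y^2\Lambda^{-2}U_1 .
\end{gather*}
Its characteristic roots are $0$ and $\pm(\xi^2+V\eta^2)^{1/2}$. The idea is that the lower order term damps the stationary mode at a rate comparable to the unbounded function $V'/V$. It amplifies the two travelling modes, but they leave before gaining much.

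\begin{lem}\label{lem:res}
Let $\re\lambda\ge1$, $\eta\in\R$, $W=\eta^2V$ and $q=\lambda^2+W+W'/(4\lambda)$. The operator $M=-\partial_x^2+q$ on $(-\infty,1/2)$, with Dirichlet condition, is invertible in $L^2$, and $\|\lambda M^{-1}\|\le C(1+\eta^2)$.
\end{lem}

\begin{proof}
On this half-line $W,W',W''\ge0$. Let $\lambda=\gamma+\ii\omega$ and $Mv=g$, and put
\[
\cE=\int|v'|^2+(|\lambda|^2+W)|v|^2,\qquad\mathcal F=\int W'|v|^2,\qquad j=\im(\bar vv').
\]
Taking the real part of $\bar\lambda\int g\bar v$, we get
\begin{equation}\label{en1}
\gamma\cE\le\tfrac14\mathcal F+\|g\|\cE^{1/2}.
\end{equation}
Next,
\[
2\re\int g\bar v'=-|v'(1/2)|^2-\int(\re q)'|v|^2+2\int(\im q)\,j .
\]
Here $(\re q)'\ge W'$, and $\im q=\omega b$ with $b=2\gamma-W'/(4|\lambda|^2)$ non-increasing in $x$. Moreover
\[
(\omega j)'=\omega^2b|v|^2-\omega\im(\bar vg),
\]
and $j$ vanishes at both ends of the half-line. Integrate from $-\infty$ if $b(x)\ge0$, and from $1/2$ otherwise. In both cases $\omega j(x)\ge-|\omega|\|v\|\|g\|$. Consequently
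\[
\mathcal F\le4\gamma\int\omega j-\frac1{2|\lambda|^2}\int W'\omega j+2\|g\|\|v'\|\le2\gamma\cE+C(1+\eta^2)\|g\|\cE^{1/2}.
\]
Together with \eqref{en1} this gives $|\lambda|\|v\|\le\cE^{1/2}\le C(1+\eta^2)\|g\|$. Finally, $M$ is an injective, relatively compact perturbation of the invertible operator $-\partial_x^2+\lambda^2$, so it is invertible.
\end{proof}

\noindent\textbf{The forward problem.}
Let $\partial_t^2u\in\cU(I)$, with $u=\partial_tu=0$ at $t_-$, and let $u$ be supported in $x<1/2$. Extend $u$ by zero for $t<t_-$. Extend it for $t>t_+$ with bounded support in $t$, keeping its regularity and its support in $x$. After a Laplace transform in $t$ and a Fourier transform in $y$, we have $\lambda^2\widehat u=\lambda M^{-1}\widehat{Lu}$. By Lemma \ref{lem:res} the multiplier $(1+\eta^2)^{-1}\lambda M^{-1}$ is bounded and holomorphic for $\re\lambda\ge1$. By the Paley--Wiener theorem it defines a bounded causal operator on $L^2(e^{-2t}dt\,dx\,dy)$. Hence, on $I$,
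\begin{equation}\label{fwd}
\|\partial_t^2u\|_0\le C\|Lu\|_2 .
\end{equation}

Suppose that $(U^k)$ is an unstable packet, and let $x_k$ be the $x$-coordinate of its centre. If $x_k\ge1/4$ along a subsequence, modify $V$ for $x<1/8$ so that it has a positive lower bound. The subsequence is then an unstable packet for a uniformly strictly hyperbolic system. This is impossible, since such a system is well-posed.

So we may assume that $x_k\le1/4$ and, after multiplication by a cut-off, that $U^k$ is supported in $x<1/2$. Define $u_k$ by $\partial_t^2u_k=U_3^k$, with zero Cauchy data. By the three equations of the system, $U_2^k-\Lambda\partial_tu_k$, $U_1^k-\Lambda^2u_k$ and $Lu_k$ are $O(h_k^\infty)$ in every $\cH^\sigma$. Then \eqref{fwd} gives $\|U^k\|_{-2}=O(h_k^\infty)$, which contradicts $\|\chi_{w_k,r}U^k\|_0\to1$. By Theorem \ref{main1} the forward problem is well-posed.

\smallskip\noindent\textbf{The backward problem.}
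For large $k$ consider the self-adjoint operator
\[
M_\eta=-\partial_x^2+\eta^2\Big(V-\frac{V'}{4k}\Big)\quad\text{on }L^2(\R),
\]
whose essential spectrum is $[0,\infty)$. On the interval $\frac1{8\sqrt k}\le x\le\frac1{4\sqrt k}$ we have $V-V'/(4k)\le-3e^{-8\sqrt k}$. The bottom of the spectrum is therefore at most $64\pi^2k-3\eta^2e^{-8\sqrt k}$, which is less than $-k^2$ for $\eta=e^{5\sqrt k}$. The bottom depends continuously on $\eta$ and is $0$ for $\eta=0$. Hence $-k^2$ is an eigenvalue for some $0<\eta<e^{5\sqrt k}$.

Let $v$ be a normalised eigenfunction. By its equation, $\|v\|_{H^\sigma}\le e^{C_\sigma\sqrt k}$. The function $u=e^{-kt+\ii\eta y}v(x)$ solves $Lu=0$. Suppose that the estimate in Theorem \ref{main1}(iv) held with data at $t=T$. Applying it to the vector $U$ associated with $\epsilon^{1/2}e^{-\epsilon^2y^2}u$ and letting $\epsilon\to0$, we would obtain
\[
k^{-1/2}\le Ce^{C\sqrt k-kT},
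\]
which is false for large $k$. This proves Theorem \ref{main4}. \qed

\begin{remark}
The example uses a flat coefficient. Whether well-posedness is reversible for differential systems with real analytic coefficients is not decided here.
\end{remark}

\end{document}
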